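# Moore–Tachikawa varieties in every genus, additive and multiplicative

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Moore–Tachikawa scheme of every connected surface and every connected complex reductive group is a reduced, irreducible, normal variety with symplectic singularities. In positive genus we compute its coordinate ring. A Morita equivalence then transfers these results to group-valued moment maps and proves the multiplicative Moore–Tachikawa conjecture of Bălibanu and Mayrand.

## 1. Introduction

Moore and Tachikawa [MT] conjectured that a simple simply connected group $G$ determines a two-dimensional TQFT whose values are holomorphic symplectic varieties, possibly singular. The circle goes to $G$, the cylinder to $T^*G$, and the disc to the product of $G$ with a Kostant slice. Gluing is Hamiltonian reduction. Bălibanu and Mayrand [BM] formulated a multiplicative version, with quasi-Hamiltonian varieties and the Steinberg slice.

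### Previous results

* Ginzburg and Kazhdan (unpublished) constructed the genus-zero spaces. Crooks and Mayrand [CM] constructed the additive TQFT with values in affine Poisson *schemes*. Write $\mathcal W_{g,n}$ for its value in genus $g$ with $n$ boundary circles.
* In type A, the $\mathcal W_{0,n}$ are Coulomb branches [BFN], so they have symplectic singularities [Be].
* In every type, $\mathcal W_{0,n}$ is normal and of finite type. This follows from Ginzburg's functoriality theorem [Gi, §2], applied to a diagonal morphism. So the additive TQFT is known to exist with values in schemes of finite type.
* In positive genus one reduces along a moment map that is not flat, and the result need not obviously be a variety. Already $\mathcal W_{1,0}$ is the quotient of a commuting scheme. Its reducedness is a theorem of Li, Nadler and Yun [LNY]. For $SL_2$, Hilbert series were computed in [HM].
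* In the multiplicative case, smooth open genus-zero spaces [BM] and a TQFT valued in shifted Lagrangian correspondences [CM] are known.

### Results

A normal variety has *symplectic singularities* if its smooth locus has a symplectic form that extends regularly to a resolution. Such a variety is Gorenstein with rational singularities [Bea]. Let $r$ be the rank of $G$.

**Theorem A.** *Let $G$ be connected reductive over $\mathbb C$. For all $g,n\ge0$, the scheme $\mathcal W_{g,n}$ is a reduced, irreducible, normal affine variety with symplectic singularities. It has dimension $n\dim G+(2-n)r$ and is flat over $\mathfrak g/\!/G$.*

The coordinate ring for $g\geq1$ is given in Proposition 8, and the Hilbert series in (4).

**Theorem B.** *Let $G$ be semisimple and simply connected. There is a two-dimensional TQFT that sends the circle to $G$, the cylinder to the double $G\times G$, and the disc to the product of $G$ with a Steinberg slice. Gluing is scheme-theoretic quasi-Hamiltonian reduction. Every value is an irreducible normal affine Hamiltonian quasi-Poisson variety with rational Gorenstein singularities. Its smooth locus is quasi-Hamiltonian, and its 2-form extends to a resolution.*

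To our knowledge, the following are new: Theorem A in positive genus beyond the closed torus, its assertion about singularities in genus zero outside type A, and Theorem B. Our proofs also recover the finite generation from [Gi] and the case of [LNY] above, without using them.

### Method

Cueca and Zhu [CZ] present one shifted symplectic stack by several groupoids, and move between them by explicit Morita equivalences. Similarly, the regular part of $[\mathfrak g/G]$ is also presented by the regular centralizer $J$, as exploited in [CM]. In that presentation the rings acquire a filtration by weights. We compute its graded pieces and show that they are orthogonal under gluing. A second Morita equivalence identifies $[G/G]$, étale locally, with additive quotients for reductive subgroups.

The filtration is an algebraic version of the Schubert filtration used for Coulomb branches and in [Gi]. The gluing argument is modelled on the computation of traces of cellular categories [EL].

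## 2. The construction

Let $\mathbf g=\mathfrak g$ in the additive case and $\mathbf g=G$ in the multiplicative case. Fix a nondegenerate invariant form on $\mathfrak g$. Put $\mathfrak c=\mathbf g/\!/G=\operatorname{Spec}A$. Let $\kappa:\mathfrak c\to\mathbf g$ be the Kostant or Steinberg section, and let $J\to\mathfrak c$ be its centralizer.

We use the following theorems of Kostant and Steinberg. The group scheme $J$ is smooth, affine and commutative. The regular locus $\mathbf g^{\rm reg}$ has complement of codimension at least two. The map
$$G\times\mathfrak c\to\mathbf g^{\rm reg},\qquad (a,c)\mapsto \operatorname{Ad}_a\kappa(c)$$
is a $J$-torsor.

The groupoid $G\times\mathbf g\rightrightarrows\mathbf g$ is 1-shifted symplectic. Additively, its 2-form is $\omega=d(x,a^{-1}da)$. Multiplicatively, $\omega$ is the 2-form of the double, which transgresses the 2-shifted form on $BG$ studied in [CZ]. The accompanying Cartan 3-form vanishes on the Steinberg slice.

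Write $\omega(a)$ and $\omega(j)$ for the restrictions to $G\times\kappa(\mathfrak c)$ and to $J$. Since $\omega$ is multiplicative,
$$\omega(aj)=\omega(a)+\omega(j).\tag{1}$$
Thus $G\times\mathfrak c$ gives a symplectic Morita equivalence [CZ, §2.4] between $G\times\mathbf g^{\rm reg}\rightrightarrows\mathbf g^{\rm reg}$ and $J$.

For $p$ outputs and $q$ inputs, transport $J$ across this equivalence:
$$X_{p,q}=(G^p\times G^q\times J)/J^{p+q},\qquad R_{p,q}=\mathbb C[X_{p,q}].$$
Elements of $R_{p,q}$ are functions $f(a,b;j)$ satisfying
$$f(\ldots,a_ij',\ldots;j)=f(a,b;j'j),\qquad f(\ldots,b_ij',\ldots;j)=f(a,b;j'^{-1}j).$$
By (1), the form $\sum\omega(a_i)-\sum\omega(b_i)+\omega(j)$ descends to the smooth irreducible variety $X_{p,q}$. It makes $X_{p,q}$ a Hamiltonian, respectively quasi-Hamiltonian, $G^{p+q}$-variety [BM, CM]. Put $\mu_i=\operatorname{Ad}_{a_i}\kappa$ and $\nu_i=\operatorname{Ad}_{b_i}\kappa$. The moment maps are $\mu_i$ and $-\nu_i$, respectively $\mu_i$ and $\nu_i^{-1}$.

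Quasi-Hamiltonian structures correspond to nondegenerate Hamiltonian quasi-Poisson structures, compatibly with fusion and reduction [AKM, §10]. So $R_{p,q}$ has a bracket in both cases.

Gluing an output to an input is the right exact functor
$$\operatorname{Gl}(N)=\big(N/I_{\mu=\nu}N\big)^G$$
on equivariant modules, where $I_{\mu=\nu}$ is the ideal of the equation $\mu=\nu$. Define
$$R_{g;p,q}=\operatorname{Gl}^g(R_{p+g,q+g}),\qquad \mathcal W_{g;p,q}=\operatorname{Spec}R_{g;p,q}.$$
No reduced structure or normalization is taken.

Setting the two glued coordinates equal to $1$ gives ring maps
$$\varepsilon:\operatorname{Gl}(R_{p+1,q+1})\to R_{p,q},\qquad
\varepsilon':\operatorname{Gl}(R_{p+1,q}\otimes R_{p',q'+1})\to R_{p+p',q+q'}.$$
For $\varepsilon'$ we evaluate both factors over the same point of $\mathfrak c$. By $G$-invariance, the result depends on the two $J$-coordinates only through their product.

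**Lemma 1.** *The map $\varepsilon'$ preserves brackets. In the additive case so does $\varepsilon$.*

*Proof.* Let $Z$ be the reduced locus $\mu=\nu$ in the smooth variety being glued. Let $P\subset Z$ be the image of the locus where both glued coordinates are $1$. Then $Z=G\cdot P$.

For $\varepsilon'$, the group $G$ acts freely on $Z$, with quotient $X_{p+p',q+q'}$. The 2-forms agree on $P$ by (1), because the fusion term vanishes where $\mu=\nu$. So this is ordinary smooth reduction.

For $\varepsilon$, we have $P=X_{p,q}$ with its symplectic form. The Hamiltonian field of an invariant function $f$ is tangent to $Z$. At a general point of $P$ it is therefore the sum of a vector $v\in TP$ and an orbit direction. Orbit directions lie in the kernel of the form on $Z$. So $v$ is the Hamiltonian vector of $f|_P$, and the brackets agree. ∎

The map $[a,b;1]\mapsto(ab^{-1},\operatorname{Ad}_b\kappa)$ identifies $X_{1,1}$ with $(G\times\mathbf g^{\rm reg},\omega)$. Hence the cylinder goes to $G\times\mathbf g$. The disc goes to $G\times\kappa(\mathfrak c)$.

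The rings $R_{p,q}$ are symmetric in the outputs and in the inputs, and different gluings commute. Cobordisms can be composed one circle at a time, and joining two circles of one component raises $g$ by definition. Therefore **the $\mathcal W_{g;p,q}$ form a TQFT as soon as $\varepsilon'$ is an isomorphism.**

## 3. A filtration on representations of $J$

Sections 3–5 treat the additive case.

### Notation

Fix $T\subset B$, with unipotent radical $U$, opposite unipotent group $U^-$, Weyl group $W$, weight lattice $\Lambda$ and dominant weights $\Lambda^+$. Let $V_\lambda$ be the irreducible representation of highest weight $\lambda$. The Kostant slice is $e+\mathfrak g^f$, for a principal triple $(e,2\rho^\vee,f)$ with $e\in\mathfrak u$. Put
$$S=\mathbb C[\mathfrak t],\qquad A_\theta=S^{W_\theta},\qquad C=\mathbb C[J],\qquad
\delta_\mu=\prod_{\alpha:\ \langle\mu,\alpha^\vee\rangle>0}\alpha^{\langle\mu,\alpha^\vee\rangle}.$$
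Let $\Delta$ be the product of all roots. Note that $w\delta_\mu=\delta_{w\mu}$. Also $\delta_{\mu+\mu'}$ divides $\delta_\mu\delta_{\mu'}$, with equality when $\mu,\mu'$ lie in one chamber.

Let $\tau$ be the product of $\operatorname{Ad}\rho^\vee(-1)$ and the pinned automorphism inducing $-w_0$. It is an involution, negates $e$ and $f$, and differs by an inner automorphism from one that inverts $T$. So $-\tau$ preserves the slice and all invariant polynomials, and hence $\tau\kappa=-\kappa$. Since a Weyl element fixing a regular element is trivial, $\tau$ inverts the regular semisimple fibres of $J$. By density it inverts $J$.

Replacing $b_i$ by $\tau(b_i)$ thus turns inputs into outputs. We write $R_n$ for the genus-zero ring with $n$ outputs. For the rest of the additive discussion, $R_{g,n}=\mathbb C[\mathcal W_{g,n}]$ denotes the genus-$g$ ring with $n$ outputs. Gluing now imposes $\mu+\tau\mu'=0$ and takes invariants under $G_\tau=\{(a,\tau a)\}$.

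Kostant's isomorphism $U^-\times(e+\mathfrak g^f)\cong e+\mathfrak b^-$ gives a morphism $u:\mathfrak t\to U^-$ with $\operatorname{Ad}_{u(t)}(e+t)=\kappa(t)$. The centralizer of $e+t$ lies in $B$. We obtain a homomorphism
$$\pi:J\times_{\mathfrak c}\mathfrak t\to T\times\mathfrak t,\qquad j\mapsto u^{-1}ju \bmod U.$$
It is $W$-equivariant and is an isomorphism where $\Delta\ne0$. Put $e^\mu=\mu\circ\pi\in C\otimes_AS$.

We use the Kostant grading. Linear functions on $\mathfrak t$ have degree $1$, the $\mu$-weight space of $V_\lambda$ has degree $\langle\mu,\rho^\vee\rangle$, and $e^\mu$ has degree $0$. Coactions and gluing maps preserve it. Doubling it gives the $\mathbb C^\times$-action required in [MT]. We write $h(M)$ for the Hilbert series of $M$, in a variable $s$.

### The filtration

Choose a real linear functional $\ell$ that is injective on $\Lambda$ and positive on simple roots. Write $\mu\preceq\theta$ if $\theta-\mu$ is in the root lattice and $\ell(\mu)\le\ell(\theta)$. Each dominant weight has finitely many dominant predecessors. Let $\mu^+$ be the dominant element of $W\mu$.

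Let $M$ be an $A$-flat $C$-comodule. Over $S[\Delta^{-1}]$, each $m\in M$ has a weight decomposition $m=\sum m_\mu$, with $w(m_\mu)=m_{w\mu}$. For $\theta\in\Lambda^+$ define
$$F_\theta M=\{m: m_\mu=0\text{ unless }\mu^+\preceq\theta\},$$
$$L_\theta(M)=\{m\in M\otimes_AA_\theta: J\text{ acts on }m\text{ by }e^\theta\}.$$
The centre of $G$ splits $M$ according to cosets of the root lattice. On each summand, $F$ is an exhaustive filtration indexed by a chain. Inductions on $\theta$ take place in one coset.

**Lemma 2.** *The formula $\sigma_\theta(m)=\delta_\theta m_\theta$ defines an injection $\operatorname{gr}_\theta M\to L_\theta(M)$.*

We call $\sigma_\theta(m)$ the *symbol* of $m$.

*Proof.* Only the regularity of $\delta_\theta m_\theta$ needs proof. The section $\kappa$ of $\operatorname{Lie}J$ acts on $M$, and acts on weight $\mu$ by the linear form $\mu\in S$. Hence
$$m_\theta=\prod_{\mu\neq\theta,\ m_\mu\ne0}\frac{\kappa-\mu}{\theta-\mu}\;m .$$
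On the other hand, $m_\theta$ has poles only along root hyperplanes.

Suppose $\theta-\mu$ is proportional to a positive root $\alpha$. Then $\mu=\theta-k\alpha$ with $k\in\mathbb Z$. The inequalities $\mu\preceq\theta$ and $s_\alpha\mu\preceq\theta$ give $1\le k\le\langle\theta,\alpha^\vee\rangle$. So the pole along $\alpha=0$ has order at most $\langle\theta,\alpha^\vee\rangle$. Since $M$ is flat and $S$ is factorial, $\delta_\theta m_\theta$ is regular. ∎

### Eigenvectors

Let $G$ act on $\mathbb C[G]$ by right translation. Abbreviate $L_\theta(V_\lambda\otimes A)$ to $L_\theta(V_\lambda)$. Put
$$B_\theta=L_\theta(\mathbb C[G]\otimes A)=\bigoplus_\lambda V_\lambda^*\otimes L_\theta(V_\lambda),$$
$$E^n_\mu=\{f\in\mathbb C[G^n]\otimes S: f(a_1j_1,\dots,a_nj_n)=e^\mu(j_1\cdots j_n)f(a)\}.$$
Tensor powers of $B_\theta$ are taken over $A_\theta$.

Let $Y_n$ be the $n$-fold fibre product of $G\times_B\mathfrak b$ over $\mathfrak t$, with $Y_0=\mathfrak t$. It is a vector bundle over $(G/B)^n$ and is projective over $\mathfrak g^n\times\mathfrak t$. For dominant $\theta$, let $\mathcal L_\theta$ be the pullback to $Y_n$ of the globally generated line bundle of weight $(\theta,\dots,\theta)$.

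We use two published results.

* **Broer's theorem [Br].** For dominant $\theta$, the bundle $\mathcal L_\theta$ on $G\times_B\mathfrak u$ has no higher cohomology. The multiplicity of $V_\lambda^*$ in its sections, graded by fibre degree, is Lusztig's polynomial $m_\lambda^\theta(s)$.
* **Kato's formula [Ka].** We have $\operatorname{ch}V_\lambda=\sum_\theta m_\lambda^\theta(s)P_\theta$, where
$$P_\theta=\frac1{W_\theta(s)}\sum_{w\in W}w\Big(e^\theta\prod_{\alpha>0}\frac{1-se^{-\alpha}}{1-e^{-\alpha}}\Big)$$
and $W_\theta(s)$ is the Poincaré polynomial of $W_\theta$.

**Lemma 3.** *Let $\theta$ be dominant.*

1. *$H^0(Y_n,\mathcal L_\theta)=E^n_\theta=S\otimes_{A_\theta}B_\theta^{\otimes n}$, and the higher cohomology vanishes.*
2. *$L_\theta(V_\lambda)$ is a graded direct summand of $V_\lambda\otimes A_\theta$, with Hilbert series $s^{\langle\theta,\rho^\vee\rangle}m_\lambda^\theta(s)h(A_\theta)$.*

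*Proof.* The map $(a,t)\mapsto([a_iu(t),e+t])_i$ is a $J^n$-torsor over the locus in $Y_n$ where all $n$ elements are regular. The complement lies over $\Delta=0$ and is a proper closed subset of each fibre over $\mathfrak t$. So it has codimension at least two, and $H^0(Y_n,\mathcal L_\theta)=E^n_\theta$.

Filter $\operatorname{Sym}\mathfrak b^*$ by powers of the ideal generated by $\mathfrak t^*$. The associated graded is $S\otimes\operatorname{Sym}\mathfrak u^*$. Broer's theorem and the Künneth formula give the vanishing and the equality $E^n_\theta=(E^1_\theta)^{\otimes_S n}$. They also show that $E^1_\theta$ is $S$-free, with fibre $H^0(G\times_B\mathfrak u,\mathcal L_\theta)$ at $0$.

The orbit of $[1,e]$ is dense in $G\times_B\mathfrak u$. So $E^1_\theta\to\mathbb C[G]\otimes S$ is injective on the fibre at $0$. By graded Nakayama it is split injective on each isotypic component.

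Flat base change gives $E^1_\theta=S\otimes_{A_\theta}B_\theta$, and faithful flatness descends the splitting to $A_\theta$. Finally, a section of fibre degree $k$ has Kostant degree $k+\langle\theta,\rho^\vee\rangle$. ∎

In particular, $L_\theta(V_\theta)$ is freely generated by $\mathbf v_\theta=u(t)v_\theta$, where $v_\theta$ is a highest weight vector. The highest weight coordinate $\xi$ satisfies $\xi(\mathbf v_\theta)=1$.

**Lemma 4.** *The symbol maps $\operatorname{gr}_\theta(V_\lambda\otimes A)\to L_\theta(V_\lambda)$ and $\operatorname{gr}_\theta C\to A_\theta e^\theta$ are bijective.*

*Proof.* Specialize $e^\mu\mapsto s^{-\langle\mu,\rho^\vee\rangle}$ in Kato's formula. Every $w\ne1$ sends some positive root to a negative simple root, so its term vanishes. Macdonald's identity
$$\prod_{\alpha>0}\frac{1-s^{1+\operatorname{ht}\alpha}}{1-s^{\operatorname{ht}\alpha}}=W(s)$$
shows that $P_\theta$ specializes to $s^{-\langle\theta,\rho^\vee\rangle}W(s)/W_\theta(s)$. Since $h(A_\theta)=h(A)W(s)/W_\theta(s)$, we get
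$$h(V_\lambda\otimes A)=\sum_\theta s^{-2\langle\theta,\rho^\vee\rangle}h(L_\theta(V_\lambda)).$$
Each $\sigma_\theta$ is injective of degree $2\langle\theta,\rho^\vee\rangle$, so each is bijective.

The comodule map $V_\theta\otimes A\to C$ given by $v\mapsto(j\mapsto\xi(jv))$ sends $\mathbf v_\theta$ to $e^\theta$. This gives the second assertion. ∎

**Proposition 5.** *For every $n\ge0$, the symbol is an isomorphism $\operatorname{gr}_\theta R_n\cong B_\theta^{\otimes n}$.*

*Proof.* The case $n=0$ is Lemma 4. For $n\geq1$, set $j=1$ and decompose under $G^n$. Put
$$M_i=V_{\lambda_i}\otimes A,\qquad N=M_1\otimes_A\cdots\otimes_AM_n.$$
Let $\rho_i:N\to N\otimes_AC$ be the coaction on the $i$th factor. The multiplicity module in $R_n$ is the equalizer $P$ of the $\rho_i$. We may assume that all $\lambda_i$ lie in one coset of the root lattice.

Let $L^\theta=\bigotimes_{A_\theta}L_\theta(V_{\lambda_i})\subset N\otimes_AA_\theta$. By Lemma 3(2), this is the intersection of the $n$ submodules obtained by imposing $L_\theta$ in a single factor. Thus $\sigma_\theta(F_\theta P)\subset L^\theta$, and we must prove equality.

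A bar will denote the fibre at $0\in\mathfrak c$. Since the submodules are direct summands in each factor, the description of $L^\theta$ as an intersection persists on this fibre.

The filtrations of $M_i$ and $C$ have free quotients, so they pass to the fibre. Identify $\operatorname{gr}_\eta C$ with $A_\eta$ by Lemma 4. The coaction of $M_i$ then induces the *split* injection
$$\sigma_\eta:\operatorname{gr}_\eta M_i\to M_i\otimes_AA_\eta .$$
It follows that, for $x\in\bar N$, we have $\rho_i(x)\in\bar N\otimes F_\eta\bar C$ if and only if $x$ lies in $F_\eta$ of the $i$th factor. In that case the leading term of $\rho_i(x)$ lies in $\overline{L_\eta(V_{\lambda_i})}$ in the $i$th factor.

Let $d$ be the restriction of $(\rho_1-\rho_i)_{i>1}$ to $F_\theta M_1\otimes M_2\otimes\cdots\otimes M_n$. After truncating $C$, it is a graded map of finite free modules, with kernel $F_\theta P$. Filter $\ker\bar d$ by the common coaction. By the preceding paragraph, its $\eta$th subquotient embeds in $\overline{L^\eta}$. Therefore
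$$\dim\ker\bar d\le\sum_{\eta\preceq\theta}\operatorname{rank}_AL^\eta
=\sum_{\eta\preceq\theta}|W\eta|\prod_i\dim (V_{\lambda_i})_\eta=\operatorname{rank}_A\ker d,$$
where the sums are over dominant $\eta$.

Semicontinuity forces equality. So $\operatorname{coker}d$ is free, $F_\theta P$ surjects onto $\ker\bar d$, and $\ker\bar d$ surjects onto $\overline{L^\theta}$. Graded Nakayama finishes the proof. ∎

## 4. Gluing

Write $\langle M,M'\rangle$ for the gluing of $M\otimes M'$ along one leg of each factor.

**Lemma 6 (orthogonality).** *We have $\langle B_\theta,B_\eta\rangle=0$ for $\theta\ne\eta$. Evaluation at $(1,1)\in G\times G$ gives an isomorphism*
$$\langle B_\theta,B_\theta\rangle\xrightarrow{\ \sim\ }\delta_\theta A_\theta,$$
*linear for both $A_\theta$-module structures.*

*Proof.* Let $\beta$ be the nondegenerate $G_\tau$-invariant form on $V_\theta$, and write $\mathbf v=\mathbf v_\theta$. Since $\tau$ inverts $J$, the action of $J$ is self-adjoint for $\beta$. So distinct weight spaces are orthogonal, and
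$$m_\theta=\frac{\beta(m,\mathbf v)}{\beta(\mathbf v,\mathbf v)}\,\mathbf v\qquad(m\in V_\theta).$$
Choose $m$ with $\beta(m,\cdot)=\xi$. Lemma 2 shows that $\beta(\mathbf v,\mathbf v)$ divides $\delta_\theta$. Both have degree $2\langle\theta,\rho^\vee\rangle$, so after rescaling $\beta$,
$$\beta(\mathbf v,\mathbf v)=\delta_\theta.\tag{2}$$

We claim that $V_\theta^*\otimes\mathbf v$ generates $B_\theta$ over $\mathbb C[\mathfrak g]$. Let $l\in L_\theta(V_\lambda)$. Proposition 5 with $n=2$ gives an element of $V_\lambda\otimes V_\theta\otimes A$ on which the two coactions agree and whose symbol is $l\otimes\mathbf v$. Contracting with $\beta$ turns it into a $J$-map
$$\phi:V_\theta\otimes A\to V_\lambda\otimes A,$$
and $\phi(\mathbf v)=l$ by (2).

By the Morita equivalence, $\phi$ comes from a $G$-equivariant map $\Phi:\mathfrak g^{\rm reg}\to\operatorname{Hom}(V_\theta,V_\lambda)$. This map extends to $\mathfrak g$. The identity $a\,l=\Phi(\operatorname{Ad}_a\kappa)\,a\mathbf v$ proves the claim.

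By right exactness, $\langle B_\theta,B_\eta\rangle$ is a quotient of
$$\langle\mathbb C[\mathfrak g]\otimes V_\theta^*,B_\eta\rangle=(V_\theta^*\otimes B_\eta)^{G_\tau}=L_\eta(V_\theta).$$
This vanishes unless $\eta\preceq\theta$. By symmetry, the pairing vanishes unless $\eta=\theta$. In that case we have maps
$$A_\theta\cong L_\theta(V_\theta)\twoheadrightarrow\langle B_\theta,B_\theta\rangle\to A_\theta.$$
Their composite is multiplication by $\delta_\theta$, by (2). The lemma follows. ∎

**Proposition 7.** *The map $\varepsilon':\langle R_{m+1},R_{n+1}\rangle\to R_{m+n}$ is an isomorphism.*

*Proof.* Summands with different central characters pair to zero. By Proposition 5 and Lemma 6, distinct graded pieces also pair to zero. So there are exact sequences
$$\langle F_{\prec\theta},F_{\prec\theta}\rangle\to\langle F_\theta,F_\theta\rangle\to\delta_\theta B_\theta^{\otimes(m+n)}\to0 .$$
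Let $x=\sum f\otimes f'$ be invariant. The weight-$\mu$ component of $\varepsilon'(x)$ is $\sum f_\mu f'_\mu$, with the glued coordinates set to $1$. Thus $\varepsilon'$ is filtered, and on symbols it is division by $\delta_\theta$:
$$\delta_\theta B_\theta^{\otimes(m+n)}\xrightarrow{\ \sim\ }B_\theta^{\otimes(m+n)}=\operatorname{gr}_\theta R_{m+n}.$$
Apply the five lemma, induct on $\theta$, and pass to the direct limit. ∎

For $g\ge1$ define the $W$-stable subring
$$\widetilde R_{g,n}=\bigoplus_{\mu\in\Lambda}\delta_\mu^{\,g-1}E^n_\mu\,e^\mu\ \subset\ R_n\otimes_AS .$$

**Proposition 8.** *For $g\ge1$, iterating $\varepsilon$ gives a Poisson embedding $R_{g,n}\hookrightarrow R_n$ with image $(\widetilde R_{g,n})^W$.*

*Proof.* Taking dominant components gives an equivariant isomorphism of $\mathbb C[\mathfrak g^n]$-modules
$$(\widetilde R_{g,n})^W\cong\bigoplus_{\theta\in\Lambda^+}\delta_\theta^{\,g-1}B_\theta^{\otimes n}.\tag{3}$$
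The module $\operatorname{Gl}(B_\theta^{\otimes2})$ is the quotient of $\langle B_\theta,B_\theta\rangle$ that identifies the two $A_\theta$-structures. These already agree by Lemma 6. So evaluation identifies $\operatorname{Gl}(B_\theta^{\otimes(n+2)})$ with $\delta_\theta B_\theta^{\otimes n}$.

First let $g=1$. The exact sequence
$$\operatorname{Gl}(F_{\prec\theta}R_{n+2})\to\operatorname{Gl}(F_\theta R_{n+2})\to\delta_\theta B_\theta^{\otimes n}\to0$$
maps under $\varepsilon$ to
$$0\to F_{\prec\theta}R_n\to F_\theta R_n\to B_\theta^{\otimes n}\to0.$$
By induction on $\theta$, the map $\varepsilon$ is injective, and the symbols of its image are exactly the modules $\delta_\theta B_\theta^{\otimes n}$. By (3), these are also the symbols of $(\widetilde R_{1,n})^W$. It therefore suffices to show that the image lies in this ring.

Let $f$ be invariant. Denote its glued output and input by $a$ and $b$, and its other coordinates by $a'$. As for the cylinder,
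$$f(a',a,b;1)=\Phi(a';ab^{-1},\operatorname{Ad}_b\kappa).$$
Here $\Phi$ is regular on $G^n\times G\times\mathfrak g$ and invariant under simultaneous conjugation of its last two arguments. Where $\Delta\neq0$, the pair $(j,\kappa(t))$ is conjugate to $(\pi(j),t)$. Hence
$$\varepsilon(f)(a';j)=\Phi(a';j,\kappa(t))=\Phi(a';\pi(j),t).$$
So all weight components of $\varepsilon(f)$ are regular in $t$, as required.

For the step from $g$ to $g+1$, apply $\operatorname{Gl}$ to each summand of (3), with $n+2$ in place of $n$. This replaces $\delta_\theta^{g-1}B_\theta^{\otimes(n+2)}$ by $\delta_\theta^{g}B_\theta^{\otimes n}$. The embedding is Poisson by Lemma 1. ∎

Consequently every $R_{g,n}$ is a domain and is free over $A$. Moreover $R_{g,n}[\Delta^{-1}]=R_n[\Delta^{-1}]$. So $\mathcal W_{g,n}$ and $X_{n,0}$ agree as Poisson schemes where $\Delta\neq0$. We write $\Omega$ for the symplectic form on this locus.

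For semisimple $G$ and $2g-2+n>0$, Lemma 3 now gives the graded character
$$\operatorname{ch}R_{g,n}=\sum_{\theta\in\Lambda^+}s^{(2g-2+n)\langle\theta,\rho^\vee\rangle}\,h(A_\theta)\prod_{i=1}^n\Big(\sum_\lambda m_\lambda^\theta(s)\operatorname{ch}V_\lambda^*(x_i)\Big).\tag{4}$$

## 5. Proof of Theorem A

### Step 1: finite generation

The ring $D=\bigoplus_{\theta\in\Lambda^+}E^n_\theta$ is finitely generated. Indeed, $\Lambda^+$ is a finitely generated monoid, the $\mathcal L_\theta$ are globally generated, and $Y_n$ is projective over an affine variety.

For $g\ge1$, the part of $\widetilde R_{g,n}$ supported on any closed chamber is isomorphic to $D$. So $\widetilde R_{g,n}$ and its $W$-invariants are finitely generated.

For $g=0$, symbols are multiplicative, so $\operatorname{gr}R_n$ is the subring $\bigoplus B_\theta^{\otimes n}$ of $D$. By Lemma 3, $D=S\cdot\operatorname{gr}R_n$ is finite over this subring. By the Artin–Tate lemma, $\operatorname{gr}R_n$ is finitely generated, and hence so is $R_n$. The ring $R_n$ is normal because $X_{n,0}$ is smooth.

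The dimension in every genus is that of $X_{n,0}$.

### Step 2: rational singularities

Let $g\geq1$ and $\widetilde{\mathcal W}=\operatorname{Spec}\widetilde R_{g,n}$. We show that $\widetilde{\mathcal W}$ is normal with rational singularities, by the method for torus actions in [LS].

Let $N_\mu$ be the weight-$\mu$ part of $\widetilde R_{g,n}$, and put $K=\operatorname{Frac}N_0$. The ring is a domain and every $N_\mu$ is nonzero, so $\widetilde R_{g,n}\otimes_{N_0}K\cong K[\Lambda]$. Fix such an isomorphism. It makes each $N_\mu$ a fractional ideal.

The map $Y_n\to\operatorname{Spec}N_0$ is projective and birational. Choose a smooth $Y'$, projective and birational over $\operatorname{Spec}N_0$, that dominates all $W$-translates of this map.

For $\mu=w\theta$ with $\theta$ dominant, global generation shows that $N_\mu\mathcal O_{Y'}$ is the pullback of $\mathcal L_\theta$ from the corresponding translate of $Y_n$. Write $N_\mu\mathcal O_{Y'}=\mathcal O(D_\mu)$. Then:

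* $\mu\mapsto D_\mu$ is additive on each chamber.
* $D_\mu+D_{\mu'}\le D_{\mu+\mu'}$, because $N_\mu N_{\mu'}\subset N_{\mu+\mu'}$.
* $H^0(Y',\mathcal O(D_\mu))=N_\mu$ and the higher cohomology vanishes, by Lemma 3 and the projection formula.

Only finitely many prime divisors occur in the $D_\mu$. After blowing up, we may assume that they have simple normal crossings.

Put $Z=\operatorname{Spec}_{Y'}\bigoplus_\mu\mathcal O(D_\mu)$. Choose local étale coordinates $y_i$ adapted to these divisors, and let $d_i(\mu)$ be the coefficient of $\{y_i=0\}$ in $D_\mu$. Then $Z$ is locally étale over the toric variety of the monoid
$$\{(\mu,k)\in\Lambda\times\mathbb Z^{\dim Y'}: k_i\ge-d_i(\mu)\text{ for all }i\}.$$
This is the set of lattice points of a convex rational polyhedral cone. So $Z$ is normal with rational singularities.

Since $N_\mu$ generates $\mathcal O(D_\mu)$, the variety $Z$ is closed in $Y'\times_{\operatorname{Spec}N_0}\widetilde{\mathcal W}$. Thus $\varphi:Z\to\widetilde{\mathcal W}$ is proper and birational. The third property above says that $R\varphi_*\mathcal O_Z=\mathcal O_{\widetilde{\mathcal W}}$. This proves the assertion.

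### Step 3: the form is regular in codimension one on $\widetilde{\mathcal W}$

Let $H=\operatorname{Spec}\widetilde R_{g,0}$. It is normal, flat over $\mathfrak t$, and equal to $T\times\mathfrak t$ where $\Delta\ne0$. By definition,
$$\widetilde R_{g,n}=\mathbb C[G^n\times H]^{J^n}.$$
Let $\widetilde{\mathcal W}^\circ$ be the open set where all moment maps take regular values. Descent along $G\times\mathfrak c\to\mathfrak g^{\rm reg}$ shows that $G^n\times H\to\widetilde{\mathcal W}^\circ$ is a $J^n$-torsor.

In particular, $\widetilde{\mathcal W}^\circ$ has the same functions as the normal affine variety $\widetilde{\mathcal W}$. So its complement has codimension at least two. It suffices to check regularity in codimension one on $G^n\times H$.

Multiplicativity of $\omega$ shows that $\omega(j)$ is unchanged when $(j,\kappa)$ is conjugated to $(z,t)\in T\times\mathfrak t$. The pullback of $\Omega$ is therefore
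$$\sum_i\omega(a_i)+d(t,z^{-1}dz).\tag{5}$$

We must examine the last term over the generic point of a hyperplane $\alpha=0$. Choose a basis $\mu_1,\dots,\mu_r$ of $\Lambda$ with $\langle\mu_1,\alpha^\vee\rangle=k>0$ and $\langle\mu_i,\alpha^\vee\rangle=0$ for $i>1$. Put $z_i=e^{\mu_i}$ and $m=k(g-1)$.

After inverting the other positive roots, $\mathbb C[H]$ is generated over the localization of $S$ by
$$x=\alpha^mz_1,\qquad y=\alpha^mz_1^{-1},\qquad z_2^{\pm1},\dots,z_r^{\pm1},$$
with the relation $xy=\alpha^{2m}$. Write $(t,z^{-1}dz)=\sum t_i\,d\log z_i$. Then $t_1=(t,\alpha^\vee)/k$ is a local equation of $\alpha=0$. Hence $dt_1\wedge d\log\alpha$ is regular, and modulo regular forms
$$dt_1\wedge d\log z_1\equiv dt_1\wedge d\log x\equiv-dt_1\wedge d\log y .$$
So (5) is regular outside $x=y=0$, which has codimension at least two.

### Step 4: conclusion

On a variety with rational singularities, every regular form on the smooth locus extends to any resolution [KS]. So $\Omega$ extends to a resolution of $\widetilde{\mathcal W}$.

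A rational form on a smooth variety is regular if its pullback under a proper, surjective, generically finite map from a smooth variety is regular, as one sees by taking the trace. Hence, for $g\geq1$, the form $\Omega$ extends to a resolution of the normal variety $\mathcal W_{g,n}=\widetilde{\mathcal W}/W$.

For $g=0$, Proposition 8 gives a birational morphism $\mathcal W_{0,n}\to\mathcal W_{1,n}$. As in [Be], we choose compatible resolutions and pull $\Omega$ back.

In every case, $\Omega$ and the Poisson bivector are regular on the smooth locus and are generically inverse to each other. So $\Omega$ is nondegenerate there. This proves Theorem A. ∎

## 6. Proof of Theorem B

Now let $\mathbf g=G$, and return to the notation of Section 2. Put $n=p+q$.

### A local Morita equivalence

Fix a semisimple element $s_0\in T$. Its centralizer $L$ is connected reductive of rank $r$. A superscript or subscript $L$ will refer to the *additive* theory of $L$.

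Choose an $L$-equivariant morphism $\phi:L\to\mathfrak l$ with $\phi(1)=0$ and $d\phi_1=\mathrm{id}$. For example, project $y-1$ equivariantly onto $\mathfrak l$ in a faithful representation. Consider also the map
$$G\times_LL\to G,\qquad[a,y]\mapsto as_0ya^{-1}.$$
At the base points, both maps are étale and preserve stabilizers, and the orbits involved are closed.

By Luna's fundamental lemma [Lu], near these orbits each map is the pullback of an étale map of categorical quotients. So there is an affine $\mathfrak c'$, étale over $\mathfrak c$ and over $\mathfrak c_L$, whose image contains the class of $s_0$, with
$$G\times_{\mathfrak c}\mathfrak c'\ \cong\ G\times_L(\mathfrak l\times_{\mathfrak c_L}\mathfrak c').\tag{6}$$
This is a Morita equivalence between the two action groupoids over $\mathfrak c'$. It preserves stabilizers, hence regular loci.

Both $\kappa$ and $[1,\kappa_L]$ are regular sections. Their transporter is a torsor under the smooth group scheme $J$, so they become conjugate on an étale cover of $\mathfrak c'$. Replace $\mathfrak c'$ by that cover. Conjugating $\kappa$ does not change the rings, the moment maps, $\varepsilon$ or $\varepsilon'$, up to right translation of the coordinates. For these objects we may therefore assume that $\kappa=[1,\kappa_L]$ and $J=J_L$ over $\mathfrak c'$.

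### The rings and the gluing

All constructions in Section 2 commute with flat base change on $\mathfrak c$. Since $G=G\times_LL$ as a right $L$-space, the ring $R_{p,q}$ over $\mathfrak c'$ is induced from $R^L_{p,q}$ along $L^n\subset G^n$.

The functor $\operatorname{Gl}$ restricts an equivariant sheaf to the diagonal and takes invariant sections. By (6), it commutes with this induction. So do $\varepsilon$ and $\varepsilon'$, which are evaluations at the common section. Therefore, in every genus,
$$\mathcal W_{g;p,q}\times_{\mathfrak c}\mathfrak c'\ \cong\ G^n\times_{L^n}\big(\mathcal W^L_{g;p,q}\times_{\mathfrak c_L}\mathfrak c'\big).\tag{7}$$

Finitely many such $\mathfrak c'$ cover $\mathfrak c$. By étale descent we obtain the following.

* By Theorem A for the groups $L$, the scheme $\mathcal W_{g;p,q}$ is of finite type and normal, with rational Gorenstein singularities.
* By Proposition 8, $R_{g;p,q}$ embeds birationally in the domain $R_{p,q}$. So $\mathcal W_{g;p,q}$ is irreducible.
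* By Proposition 7, $\varepsilon'$ is an isomorphism. It preserves brackets by Lemma 1.

By Section 2, we have a TQFT with the required values on the cylinder and the disc.

### The 2-form

Work first over the regular semisimple locus. There each $\mathcal W_{g;p,q}$ is identified with $X_{p,q}$, and we check that the identification preserves brackets.

Fuse the two glued legs of $X_{p+1,q+1}$, and let $P\subset Z$ be as in Lemma 1. By the moment condition, the bracket vector field of a function invariant under the gluing group is tangent to $Z$. The orbit directions of that group lie in the kernel of the form on $Z$, and the form restricts on $P$ to that of $X_{p,q}$.

In the correspondence of [AKM, §10], the bracket vector field of a function is determined by its contraction with the 2-form and its image under the moment map. Both are expressed through the differential of the function, the action and the moment map. For an invariant function, the glued factor contributes nothing to either expression. So the proof of Lemma 1 applies, and $\varepsilon$ preserves brackets.

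It remains to extend the generic form $\Omega$. Let $g\ge1$. By Steps 2 and 3, the right side of (7) has the finite cover
$$G^n\times_{L^n}(\widetilde{\mathcal W}^L\times_{\mathfrak c_L}\mathfrak c').$$
This cover has rational singularities. Outside codimension two, it is the quotient of $G^n\times(H^L\times_{\mathfrak c_L}\mathfrak c')$ by $J^n$.

On $T\times T$, the form of the double is a constant multiple of $(t^{-1}dt,z^{-1}dz)$. So, analytically near the fibre over $s_0$, the pullback of $\Omega$ is a regular form plus a multiple of
$$d(t',z^{-1}dz),\qquad t'=\log(s_0^{-1}t).$$
The coordinate $t'$ differs from the additive coordinate $\phi(s_0^{-1}t)$ by a $W_L$-equivariant local biholomorphism. Thus $(t',\alpha^\vee)$ is a local equation of the hyperplane $\alpha=0$, for each root $\alpha$ of $L$. This is all that the calculation in Step 3 used. Since $s_0$ was arbitrary, Step 4 shows that $\Omega$ extends to a resolution in every genus.

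Finally, the relation between the bivector $\Pi$ and the form in [AKM, §10] says that $\mathrm{id}-\Pi^\sharp\Omega^\flat$ equals a regular expression in the moment map with values in orbit directions. It holds generically, hence on the whole smooth locus. There the image of $\Pi^\sharp$ and the orbit directions span the tangent space. So $\Pi$ is nondegenerate, and the smooth locus is quasi-Hamiltonian. ∎
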